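\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{natbib}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\C{\mathcal{C}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\cover}{cover}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\title{Cox's Theorem for Every Prior and the Limits of\\ Bayesian Difference-in-Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines what happens to Bayesian credible intervals outside the root-$n$ regime of semiparametric Bernstein--von Mises theorems. Take any prior, any i.i.d.\ model and any real parameter. We prove that if the equal-tailed intervals shrink at a definite rate polynomially slower than $n^{-1/2}$, then at prior-almost every truth their frequentist coverage comes arbitrarily close to zero infinitely often. Cox found this phenomenon for norm balls under Gaussian priors. Our theorem restricts neither the prior nor the likelihood, and the exponent $1/2$ is sharp. A second theorem needs no condition on the length of the intervals: when the optimal rate over a class is polynomially slower than root-$n$, every prior that gives the class positive probability has worst-case coverage tending to zero nearby. In difference-in-differences designs, the results apply under limited overlap, under rough confounding, and to conditional effects. In the last two cases valid frequentist intervals of optimal order exist.
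\end{abstract}

{\small\noindent\textsc{Keywords}: Credible intervals, frequentist coverage, Cox--Freedman phenomenon, difference-in-differences, limited overlap.}

\section{Introduction}

Difference-in-differences (DiD) studies with covariates must adjust for an unknown trend function before they can estimate the average treatment effect on the treated (ATT). A Bayesian analysis does so by integrating this function out and reporting an interval between two posterior quantiles. \citet{BLY2024} justify such intervals through semiparametric Bernstein--von Mises (BvM) theorems. Their results concern the regular case, in which overlap is strong, the nuisance functions are smooth, and the interval has length of order $n^{-1/2}$. Applications often fall outside this case. Overlap may be limited, confounding may be rough, or the target may be an effect at given covariate values. One might hope that a well-chosen prior makes the interval widen by the right amount and keep its coverage, at least for the data distributions that the prior itself regards as typical.

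We prove two theorems which show that this hope fails. Both hold for arbitrary priors and arbitrary i.i.d.\ models. The first concerns a fixed truth. Suppose that the credible intervals have lengths of exact order $s_n$, where $s_n$ decreases polynomially more slowly than $n^{-1/2}$. Then, for prior-almost every truth,
\[
\liminf_{n\to\infty}P\big(\tau(P)\in\C_n(\alpha)\big)=0,
\]
where $\tau(P)$ is the parameter and $\C_n(\alpha)$ is the $100(1-\alpha)\%$ equal-tailed interval. The rate may depend on the truth, as it does under hierarchical priors. Nothing is assumed about the shape of the posterior. The prior cannot be blamed for a mismatch with the truth, since the truth is drawn from it.

The second theorem drops the assumption on the lengths and concerns uniform coverage. Suppose that the parameter can be estimated at rate $n^{-r}$ with $r<1/2$ over some class, and that this rate is locally unimprovable. Then every prior that gives the class positive probability has worst-case coverage tending to zero. For DiD with $p$ covariates, this applies to the ATT when the trend function and the propensity score have smoothness below $p/4$ and the control covariate density is smooth. It applies to the conditional ATT at every finite smoothness. Elementary frequentist intervals are uniformly valid in both problems.

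The closest earlier result is due to \citet{Cox1993}. For nonparametric regression with a Gaussian prior, he showed that the coverage of posterior norm balls falls below any $\varepsilon>0$ infinitely often with prior probability one. \citet{Freedman1999} and \citet{Johnstone2010} gave related examples in the Gaussian sequence model. These arguments use an explicit Gaussian posterior. Other negative results treat particular priors \citep{Szabo2014,RSH2020}, partial identification \citep{MS2012}, or procedures that ignore the propensity score \citep{RR1997,RBGK2014}. To our knowledge, no earlier published result shows for all priors that coverage collapses to zero.

Our theorems also account for the form of the known positive results. Semiparametric BvM theorems \citep{CR2015,RV2020,BLY2025,Rosa2026} operate at the root-$n$ rate. At slower rates, coverage has been obtained by undersmoothing \citep{KVZ2011} or by enlarging the credible set \citep{SVZ2015,Kleijn2021}. An undersmoothing prior gives probability zero to the smoothness class on which it is valid, and our second theorem shows that this feature is unavoidable. \citet{MN2016} and \citet{DRS2020} construct priors with exact coverage on finite or compact parameter spaces, but for a fixed experiment and other types of credible sets.

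The proofs combine three classical ingredients. These are the martingale view of posteriors \citep{Doob1949}, the fact that the truth is distributed as a posterior draw given the data, and the fact that averaging independent replicates reduces variance but not bias, which underlies the impossibility argument of \citet{DS1989}. The new step is an exponential weight that selects truths lying at the edge of their own posterior. The passage to uniform coverage follows the reasoning of \citet{Low1997}.

Section \ref{sec:setup} introduces the DiD design and the Bayesian framework. Sections \ref{sec:typical} and \ref{sec:worst} state the general theorems, and Section \ref{sec:did} applies them to DiD. Section \ref{sec:ext} discusses extensions. Appendix \ref{app:main} proves the general theorems, and Appendix \ref{app:low} verifies their assumptions in the applications.

\section{Setup}\label{sec:setup}

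\subsection{The DiD Design}

For each unit we observe $Z=(\Delta Y,D,X)$, where $\Delta Y$ is the change in the outcome between two periods, $D$ indicates treatment in the second period, and $X$ contains pre-treatment covariates. Write $m_d(x)=\E_P[\Delta Y\mid D=d,X=x]$, and let $f_d$ be the density of $X$ given $D=d$. Under no anticipation, conditional parallel trends and overlap \citep{HIT1997,Abadie2005}, the ATT and the conditional ATT at $x_0$ are
\begin{equation}\label{eq:att}
\tau^{\mathrm{ATT}}(P)=\int(m_1-m_0)f_1,\qquad \tau^{x_0}(P)=m_1(x_0)-m_0(x_0).
\end{equation}
The odds of treatment are proportional to $f_1/f_0$.

\subsection{A Bayesian Framework}

The general theory does not use this structure. Let $Z_1,Z_2,\ldots$ be i.i.d.\ with law $P$ on a standard Borel space, and put $Z^{(n)}=(Z_1,\ldots,Z_n)$. We also write $P$ and $\E_P$ for probabilities and expectations under the product law. The parameter $\tau=\tau(P)$ is a measurable real function of $P$. A prior $\Pi$ is any probability measure on the laws $P$. The symbols $\P$ and $\E$ refer to the joint distribution in which $P$ is drawn from $\Pi$ and the data are then drawn from $P$.

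Fix any version of the posterior. Let $\mu_n$ be the posterior law of $\tau$ given $Z^{(n)}$, with quantiles $q_n(a)=\inf\{t:\mu_n(-\infty,t]\ge a\}$. For a fixed $\alpha\in(0,1)$, the credible interval and its frequentist coverage are
\[
\C_n(\alpha)=[q_n(\alpha/2),\,q_n(1-\alpha/2)],\qquad \cover_n(P)=P\big(\tau(P)\in\C_n(\alpha)\big).
\]
We write $|I|$ for the length of an interval $I$. For a measurable set $A$ of laws, define
\[
\epsilon_n(A)=\E\big|\one_A(P)-\Pi(A\mid Z^{(n)})\big|.
\]
By the strong law of large numbers, $P$ is almost surely a measurable function of the infinite sample. Martingale convergence therefore gives $\epsilon_n(A)\to0$ for every prior and every $A$.

\section{Theory for Prior-Typical Truths}\label{sec:typical}

\subsection{High-level Assumption}

Our only condition concerns the lengths of two credible intervals.

\begin{assumption}[Slow Rate at $P$]\label{as:slow}
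There are $\alpha'\in(0,\alpha)$, $r\in[0,1/2)$ and a positive sequence $s_n\downarrow0$ such that $n^rs_n$ is eventually nondecreasing and, under $P$,
\[
|\C_n(\alpha')|=O_P(s_n)\qquad\text{and}\qquad s_n=O_P\big(|\C_n(\alpha)|\big).
\]
\end{assumption}

For example, the assumption holds if the 95\% and 99\% intervals both have length of exact order $n^{-r_0}(\log n)^b$ with $0<r_0<1/2$. Logarithmic rates are also allowed. The upper bound holds whenever the posterior contracts at rate $s_n$, and the lower bound says that the reported interval is not of smaller order. All of $\alpha'$, $r$ and $s_n$ may depend on $P$.

\subsection{A Cox Theorem for Arbitrary Priors}

The upper density of a set $\mathcal N$ of integers is $\limsup_n n^{-1}\#(\mathcal N\cap[1,n])$.

\begin{theorem}\label{thm:cox}
Let $\Pi$ be any prior and $\tau$ any real parameter. For $\Pi$-almost every $P$ at which Assumption \ref{as:slow} holds,
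\[
\liminf_{n\to\infty}\cover_n(P)=0.
\]
Moreover, for every $c>0$ the set $\{n:\cover_n(P)<c\}$ has positive upper density.
\end{theorem}

Theorem \ref{thm:cox} requires no likelihood, no domination, and no prior mass or entropy condition. It is compatible with the inequality $\int\cover_n\,d\Pi\ge1-\alpha$, which holds for every $n$, because the bad sample sizes differ from one truth to another. The theorem gives no useful numerical value for their density.

\begin{remark}[Idea of the Proof]
Split $kn$ observations into $k$ blocks and average suitable summaries of the blocks. This determines $\tau$ plus a bias to within $s_n/\sqrt k$. The posterior spread at sample size $kn$ is of order $s_{kn}$, which is much larger when $k$ is large. The remaining uncertainty is thus almost entirely about the bias, and the bias is a fixed feature of $P$. A truth whose bias is extreme among those that the prior finds plausible lies at the edge of its posterior in nearly every sample. The proof selects such truths by an exponential weight. It then shows that they cannot be covered at many different scales.
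\end{remark}

\begin{remark}[Sharpness]\label{rem:sharp}
The restriction $r<1/2$ cannot be removed, even for rates slower than root-$n$. Let $Z_i$ have independent coordinates $N(\theta_j,1)$, $j\ge1$. Let $\theta_j=2^{-j}\zeta_j$ with independent standard normal $\zeta_j$, and take $\tau=\sum_j\theta_j$. The posterior of $\tau$ is normal with variance $\sum_j(4^j+n)^{-1}$. Its mean is normally distributed with variance $\sum_jn(4^j+n)^{-2}$. Both variances are asymptotic to $(\log_4n)/n$. The bias is $-\sum_j2^j\zeta_j/(4^j+n)$, which is $O(\sqrt{\log\log n/n})$ because $|\zeta_j|=O(\sqrt{\log(j+1)})$ almost surely. Hence the length has order $\sqrt{\log n/n}$, and $\cover_n(P)\to1-\alpha$ for $\Pi$-almost every $P$.
\end{remark}

\section{Theory for Worst-Case Coverage}\label{sec:worst}

We now replace the condition on the posterior by a condition on the statistical problem.

\subsection{High-level Assumption}

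Let $\mathcal P_0$ and $\mathcal P_1$ be two sets of laws, with $\mathcal P_0$ measurable. In the applications, $\mathcal P_1$ is a small neighborhood of $\mathcal P_0$.

\begin{assumption}[Optimal Rate]\label{as:opt}
For some $r\in[0,1/2)$ the following hold.

(i) There are estimators $T_n$ and a constant $C$ such that $P(|T_n-\tau(P)|\le Cn^{-r})\ge1/2$ for all large $n$ and all $P\in\mathcal P_0$.

(ii) For every $\eta>0$ there is $\delta>0$ with the following property. For all large $n$ and all $P\in\mathcal P_0$, some finite mixture of product laws $Q^n$, each with $Q\in\mathcal P_1$ and $\tau(Q)\ge\tau(P)+\delta n^{-r}$, lies within total variation distance $\eta$ of $P^n$.
\end{assumption}

Parts (i) and (ii) are the usual upper and lower bounds of minimax theory. Neither involves the prior.

\subsection{Failure of Uniform Coverage}

We first state a finite-sample bound. It says that every posterior has truths above which it extends no further than the standard error of an average of $k$ block estimates.

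\begin{theorem}\label{thm:edge}
Let $c,u\in(0,1)$ and $C_0=(8/c)\log\big(32e/(uc^2)\big)$. Let $k\ge C_0^2$, $n$ and $N\ge kn$ be integers, and let $h>0$. Suppose that an estimator $T$ based on $n$ observations satisfies $P(|T-\tau(P)|\le h)\ge c$ for all $P$ in a measurable set $A$. Then, for every prior $\Pi$,
\[
\Pi\Big\{P\in A:\ P\Big(q_N(1-u)\ge\tau(P)+\frac{C_0h}{\sqrt k}\Big)<c\Big\}\ \ge\ \frac{e^{-\sqrt k}}{2}\,\Pi(A)-\frac{32}{c^2}\,\epsilon_N(A).
\]
\end{theorem}

When the optimal rate is $n^{-r}$ with $r<1/2$, the margin $h/\sqrt k$ is too small to reach alternatives that the data cannot rule out. This yields the following result.

\begin{theorem}\label{thm:honest}
Let Assumption \ref{as:opt} hold. For every prior with $\Pi(\mathcal P_0)>0$,
\[
\lim_{n\to\infty}\ \inf_{Q\in\mathcal P_1}\cover_n(Q)=0.
\]
\end{theorem}

\begin{remark}[Undersmoothing Is Necessary]
The prior in Theorem \ref{thm:honest} is unrestricted outside $\mathcal P_0$, and $\Pi(\mathcal P_0)$ may be arbitrarily small. A prior whose intervals have coverage bounded away from zero on $\mathcal P_1$ must therefore give $\mathcal P_0$ probability exactly zero. Adding a rough component or a heavy-tailed hyperprior does not help, as long as the class keeps positive probability.
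\end{remark}

\section{Consequences for Difference-in-Differences}\label{sec:did}

\subsection{Limited Overlap}

Limited overlap can make the efficiency bound for a treatment effect infinite \citep{KT2010}. The following design illustrates Theorem \ref{thm:cox} with non-Gaussian priors. Let $X$ take values in $\{1,2,\ldots\}$, with $P(D=1)=1/2$ and
\[
f_1(j)\propto j^{-\kappa_1},\qquad f_0(j)\propto j^{-\kappa_0},\qquad \kappa_1>1,\quad\kappa_0>2\kappa_1-1.
\]
Then $\sum_jf_1(j)^2/f_0(j)=\infty$. Given $(D,X)$, let $\Delta Y$ be $N(\beta_0,1)$ for treated units and $N(\beta_X,1)$ for controls. The ATT is $\beta_0-\sum_{j\ge1}f_1(j)\beta_j$.

\begin{proposition}[Limited Overlap]\label{prop:overlap}
Let the prior make $\beta_0,\beta_1,\ldots$ i.i.d.\ with any log-concave density. Then Assumption \ref{as:slow} holds for the ATT with $s_n=n^{-(2\kappa_1-1)/(2\kappa_0)}$. Consequently $\liminf_n\cover_n(P)=0$ for $\Pi$-almost every $P$.
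\end{proposition}

Here the posterior does respond to the lack of overlap by widening the interval. Coverage collapses nonetheless, although the likelihood is correct and the truth is drawn from the prior.

\subsection{Rough Confounding and Conditional Effects}

Now let $X\in[0,1]^p$. Write $\|\cdot\|_s$ for the H\"older norm of order $s$, based on the derivatives of order strictly less than $s$. For $B>2$, consider the laws that satisfy
\begin{gather*}
1/B\le P(D=1)\le1-1/B,\qquad 1/B\le f_0,f_1\le B,\\
\E_P[(\Delta Y)^4\mid D,X]\le B,\qquad \mathrm{Var}_P(\Delta Y\mid D=0,X)\ge1/B.
\end{gather*}
Let $\mathcal P(B)$ be the subclass described in one of the following two cases.
\begin{enumerate}
\item[(a)] \emph{The ATT.} Here $0<s<p/4$, $t\ge4sp/(p-4s)$, and $\|m_0\|_s,\|f_1\|_s,\|f_0\|_t\le B$. We set $\tau=\tau^{\mathrm{ATT}}$ and $r=4s/(4s+p)$.
\item[(b)] \emph{The conditional ATT.} Here $s>0$ is arbitrary, $x_0\in(0,1)^p$, and $\|m_0\|_s,\|m_1\|_s\le B$. We set $\tau=\tau^{x_0}$ and $r=s/(2s+p)$.
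\end{enumerate}
In case (a) the trend function and the propensity score both have smoothness $s$. This is the DiD version of the missing data model of \citet{Robins2017}.

\begin{proposition}[No Uniformly Valid Prior]\label{prop:holder}
Consider case (a) or (b), and let $B'>B$ and $\varepsilon>0$. Let $\Pi$ be any prior and $A\subset\mathcal P(B)$ any measurable set with $\Pi(A)>0$. Let $A^\varepsilon$ consist of the laws $Q\in\mathcal P(B')$ that have a density with $|dQ/dP-1|\le\varepsilon$ relative to some $P\in A$. Then
\[
\inf_{Q\in A^\varepsilon}\cover_n(Q)\to0.
\]
In contrast, there are confidence intervals of length $O(n^{-r})$ whose coverage is at least $1-\alpha$ uniformly over $\mathcal P(B')$ for all large $n$.
\end{proposition}

Proposition \ref{prop:holder} separates Bayesian from frequentist inference. It includes priors that depend on the propensity score in any way. The failure occurs arbitrarily close to every subset of the class that has positive prior probability. If outcomes are binary under the laws in $A$, they are also binary under the laws at which coverage fails.

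\begin{remark}[Relation to the BvM Theorems]
There is no conflict with \citet{BLY2024}. Their intervals have root-$n$ length, and their Dirichlet process prior gives probability zero to continuous covariate distributions. The threshold $p/4$ is the one at which root-$n$ estimation becomes possible in the model of \citet{Robins2017}. We do not prove a converse above it. The smoothness of $f_0$ is used only to attain the rate $n^{-r}$, and any other estimator attaining this rate on $A$ would serve.
\end{remark}

\section{Extensions}\label{sec:ext}

\subsection{Clustered Data and Staggered Entry}

Sections \ref{sec:typical} and \ref{sec:worst} place no structure on $Z$ or $\tau$. They apply to i.i.d.\ clusters with arbitrary dependence within clusters, with $n$ the number of clusters. They also apply to the group-time effects of \citet{CS2021} and to any scalar aggregate of these effects.

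\subsection{Priors That Depend on the Sample Size}

Theorem \ref{thm:edge} holds for each prior and sample size separately. With $\phi=\Pi(A\mid Z^{(N)})$ we have $\epsilon_N(A)=2\E[\phi(1-\phi)]\le2\Pi(A^c)$. The proof of Theorem \ref{thm:honest} therefore applies unchanged to any sequence of priors with $\Pi_n(\mathcal P_0)\to1$.

\section{Conclusion}

This paper shows that the root-$n$ rate in semiparametric BvM theorems reflects a limit of Bayesian inference itself. When credible intervals shrink at a definite, polynomially slower rate, their coverage collapses infinitely often at almost every truth drawn from the prior. When the problem itself has such a rate, no prior that gives it positive probability is uniformly valid. Our results concern equal-tailed intervals and proper priors. Highest posterior density sets and priors estimated from the data remain to be studied.

\appendix

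\section{Proofs of Main Results}\label{app:main}

Throughout, $\tau$ stands for $\tau(P)$. Events may depend on both $P$ and the data. The definition of the quantiles gives, for $0<a<b<1$,
\begin{equation}\label{eq:quant}
\mu_N[q_N(a),q_N(b)]\ge b-a,\qquad \mu_N[q_N(a),\infty)\ge1-a.
\end{equation}

Given integers $k$ and $n$, split $Z^{(kn)}$ into $k$ consecutive blocks of size $n$. Let $G_j$ be a distribution function on $\mathbb R$ that depends measurably on block $j$ only. Define
\begin{equation}\label{eq:weight}
W(t)=\frac1{\sqrt k}\sum_{j=1}^kG_j(t),\qquad w(t)=\exp\lfloor W(t)\rfloor .
\end{equation}
Both functions are nondecreasing and determined by $Z^{(kn)}$, and $1\le w\le e^{\sqrt k}$. The first lemma shows that $w(\tau)$ is nearly deterministic given $P$, however large $k$ is.

\begin{lemma}\label{lem:tilt}
For every $P$ and every event $E$, we have $\E_P[w(\tau)\one_E]\ge\frac14P(E)^2\,\E_P[w(\tau)]$.
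\end{lemma}

\begin{proof}
Put $\xi=W(\tau)-\E_PW(\tau)$ and $\bar w=\exp(\E_PW(\tau))$, so that $e^{-1}\bar we^\xi\le w(\tau)\le\bar we^\xi$. Under $P$ the variables $G_j(\tau)$ are independent with values in $[0,1]$. Hoeffding's lemma gives $\E_Pe^{\pm\xi}\le e^{1/8}$. By the Cauchy--Schwarz inequality, $P(E)^2\le\E_P[e^\xi\one_E]\,\E_P[e^{-\xi}]$. Hence
\[
\E_P[w(\tau)\one_E]\ge e^{-9/8}\bar wP(E)^2\ge e^{-5/4}P(E)^2\,\E_P[w(\tau)],
\]
and $e^{-5/4}>1/4$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $A'\subset A$ be measurable and $c\in(0,1)$. Let $E_1,\ldots,E_L$ be events with $P(E_l)\ge c/2$ for all $l$ and all $P\in A'$. Put $S=L^{-1}\sum_l\one_{E_l}$, and suppose that for some $N$
\begin{equation}\label{eq:bayes}
\E[w(\tau)S\mid Z^{(N)}]\le\frac{c^2}{32}\,\E[w(\tau)\mid Z^{(N)}]\quad\text{almost surely}.
\end{equation}
Then $\Pi(A\setminus A')\ge\frac12e^{-\sqrt k}\,\Pi(A)-32c^{-2}\epsilon_N(A)$.
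\end{lemma}

\begin{proof}
Multiply \eqref{eq:bayes} by $\Pi(A\mid Z^{(N)})$ and take expectations. Replacing this factor by $\one_A(P)$ changes each side by at most $e^{\sqrt k}\epsilon_N(A)$. With $V(P)=\E_P[w(\tau)]$, Lemma \ref{lem:tilt} then gives
\[
\frac{c^2}{16}\int_{A'}V\,d\Pi\le\E[\one_A(P)w(\tau)S]\le\frac{c^2}{32}\int_AV\,d\Pi+2e^{\sqrt k}\epsilon_N(A).
\]
Therefore $\int_{A\setminus A'}V\,d\Pi\ge\frac12\int_AV\,d\Pi-32c^{-2}e^{\sqrt k}\epsilon_N(A)$. The claim follows from $1\le V\le e^{\sqrt k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cox}]
Write $\ell_N=|\C_N(\alpha)|$ and $\ell_N'=|\C_N(\alpha')|$. We may take $\alpha'$ rational, since increasing it only shortens $\C_N(\alpha')$. We show that every $P$ which satisfies Assumption \ref{as:slow} and violates the conclusion lies in one of countably many $\Pi$-null sets.

\smallskip\noindent\emph{Step 1: The exceptional sets.}
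Fix rational numbers $c\in(0,1)$ and $\alpha'\in(0,\alpha)$, and positive integers $M$ and $k$. Put
\[
u=\frac\alpha2,\qquad a=\frac{\alpha-\alpha'}2,\qquad L=\Big\lceil\frac{64}{auc^2}\Big\rceil,\qquad x_l=(9M^4)^{L-l}\,\frac{6M^2}{c\sqrt k}\quad(0\le l\le L).
\]
For a block size $n$, let $I_j$ be the interval $\C_n(\alpha)$ computed from block $j$ alone, and put $H=|I_1|$. Let $G_j$ be the distribution function of the uniform law on the interval with the same center as $I_j$ and three times its length. This law is a point mass if $|I_j|=0$. Define $W$ and $w$ by \eqref{eq:weight}.

For $1\le l\le L$, let $E_{n,l}$ be the event that both of the following hold:
\begin{enumerate}
\item[(E1)] $H>0$, and at least $ck/2$ blocks satisfy $\tau\in I_j$ and $x_LH\le|I_j|\le M^2H$;
\item[(E2)] for some $N\ge kn$ we have $\tau\in\C_N(\alpha)$ and $4x_lH\le\ell_N\le\ell_N'<x_{l-1}H$.
\end{enumerate}
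Let $A=A(c,\alpha',M,k)$ be the set of $P$ such that $\min_lP(E_{n,l})\ge c/2$ for all $n$ outside a set of density zero. This set is measurable.

\smallskip\noindent\emph{Step 2: Every counterexample lies in some $A$.}
Suppose that $P$ satisfies Assumption \ref{as:slow} and that, for some $c>0$, the set $\mathcal N=\{n:\cover_n(P)<c\}$ has density zero. Decreasing $c$, we may take it rational and less than one. Call a sample of size $N$ \emph{regular} if $s_N/M\le\ell_N\le\ell_N'\le Ms_N$. Choose $M$ so that this has probability at least $1-c/8$ for all large $N$. Since $r<1/2$, we can then choose $k$ so large that
\begin{equation}\label{eq:k}
8M^2x_1<k^{-r}\qquad\text{and}\qquad e^{-kc^2/8}\le c/4.
\end{equation}
In particular $x_L\le M^{-2}$.

Let $n\notin\mathcal N$ be large. Each block is regular and has $\tau\in I_j$ with probability at least $3c/4$. By Hoeffding's inequality, at least $ck/2$ blocks have both properties, except with probability $c/4$. If block $1$ is regular as well, these blocks satisfy $M^{-2}H\le|I_j|\le M^2H$, so (E1) holds.

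Next fix $l$, and let $N^*$ be the first $N\ge kn$ with $s_N\le8M^2x_ls_n$. Since $s_{kn}\ge k^{-r}s_n$, \eqref{eq:k} implies $N^*>kn$. For $N^*\le N\le2N^*$ we have $s_N\ge4^{-r}s_{N^*-1}\ge s_{N^*-1}/2$, and therefore
\[
4M^2x_ls_n\le s_N\le8M^2x_ls_n.
\]
Because $\mathcal N$ has density zero and $n$ is large, some $N$ in this range lies outside $\mathcal N$. Fix such an $N$. If block $1$ and $Z^{(N)}$ are both regular, then
\[
\ell_N\ge s_N/M\ge4x_lH,\qquad \ell_N'\le Ms_N\le8M^4x_lH<x_{l-1}H.
\]
Since $\cover_N(P)\ge c$, we conclude that $P(E_{n,l})\ge c-c/4-2(c/8)=c/2$. Hence $P\in A$.

\smallskip\noindent\emph{Step 3: The posterior on $E_{n,l}$.}
Fix $n$. For integers $i\ge0$ define
\begin{gather*}
K_i=\{t:\lfloor W(t)\rfloor=i\},\qquad K_{\ge i}=\bigcup_{j\ge i}K_j,\\
R_{l,i}=\{t:x_lH\le\dist(t,K_i)<x_{l-1}H\},
\end{gather*}
with $R_{l,i}$ empty if $K_i$ is empty. These sets are determined by $Z^{(kn)}$. For fixed $i$, the sets $R_{1,i},\ldots,R_{L,i}$ are disjoint. We claim that on $E_{n,l}\cap\{\tau\in K_i\}$,
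\begin{equation}\label{eq:claim}
\mu_N(K_{\ge i})\ge u\quad\text{and}\quad\mu_N(R_{l,i})\ge a\quad\text{for some }N\ge kn.
\end{equation}

For each block counted in (E1), $G_j$ has slope at least $1/(3M^2H)$ on $[\tau-x_LH,\tau+x_LH]$. Thus $W$ increases on this interval at a rate of at least $c\sqrt k/(6M^2H)=1/(x_LH)$. It follows that
\begin{equation}\label{eq:cell}
K_i\subset(\tau-x_LH,\ \tau+x_LH).
\end{equation}
Take $N$ from (E2). We have $[\tau,\infty)\subset K_{\ge i}$ and $\tau\le q_N(1-u)$, so \eqref{eq:quant} gives $\mu_N(K_{\ge i})\ge u$.

One endpoint of $\C_N(\alpha)$ is at distance at least $2x_lH$ from $\tau$. Consider the closed interval between this endpoint and the endpoint of $\C_N(\alpha')$ on the same side. By \eqref{eq:quant} it has posterior mass at least $a$. Its points $t$ satisfy $2x_lH\le|t-\tau|<x_{l-1}H$, so by \eqref{eq:cell} they lie in $R_{l,i}$. This proves \eqref{eq:claim}.

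\smallskip\noindent\emph{Step 4: A martingale bound.}
Let $\P'$ and $\E'$ denote probability and expectation conditional on $Z^{(kn)}$. Let $R$ be a Borel set determined by $Z^{(kn)}$, and let $\nu\ge kn$ be a stopping time of the data. Since $\mu_N(R)=\P(\tau\in R\mid Z^{(N)})$, summing over the values of $\nu$ gives
\begin{equation}\label{eq:stop}
\E'[\mu_\nu(R)\one\{\nu<\infty\}]=\P'(\nu<\infty,\ \tau\in R).
\end{equation}
Define the stopping times
\[
\sigma_i=\inf\{N\ge kn:\mu_N(K_{\ge i})\ge u\},\qquad \nu_{l,i}=\inf\{N\ge\sigma_i:\mu_N(R_{l,i})\ge a\}.
\]
By \eqref{eq:claim}, $\nu_{l,i}$ is finite on $E_{n,l}\cap\{\tau\in K_i\}$. Applying \eqref{eq:stop} first to $\nu_{l,i}$ and then to $\sigma_i$, and using that the sets $R_{l,i}$ are disjoint, we obtain
\begin{align*}
\sum_{l=1}^L\P'(E_{n,l},\ \tau\in K_i)
&\le\sum_{l=1}^L\P'(\nu_{l,i}<\infty)\le\frac1a\sum_{l=1}^L\P'(\sigma_i<\infty,\ \tau\in R_{l,i})\\
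&\le\frac1a\,\P'(\sigma_i<\infty)\le\frac{\mu_{kn}(K_{\ge i})}{au}.
\end{align*}
Now multiply by $e^i$, the value of $w$ on $K_i$, and sum over $i$. Since $\sum_{i\le j}e^i\le2e^j$,
\[
\E'\Big[w(\tau)\sum_{l=1}^L\one_{E_{n,l}}\Big]\le\frac2{au}\sum_je^j\mu_{kn}(K_j)=\frac2{au}\,\E'[w(\tau)].
\]
By the choice of $L$, this implies \eqref{eq:bayes} with $N=kn$.

\smallskip\noindent\emph{Step 5: Each $A$ is null.}
Let $A_n=\{P\in A:\min_lP(E_{n,l})\ge c/2\}$. By Lemma \ref{lem:local} and $\epsilon_{kn}(A)\to0$,
\[
\liminf_{n\to\infty}\Pi(A\setminus A_n)\ge\tfrac12e^{-\sqrt k}\,\Pi(A).
\]
On the other hand, the definition of $A$ and bounded convergence give $m^{-1}\sum_{n\le m}\Pi(A\setminus A_n)\to0$. Hence $\Pi(A)=0$. There are only countably many choices of $(c,\alpha',M,k)$, so Step 2 proves the statement about upper density. The statement about the limit inferior follows from it.
\end{proof}

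\begin{proof}[Proof of Theorem \ref{thm:edge}]
Let $T_j$ be the estimator computed from block $j$. Let $G_j$ be the distribution function of the uniform law on $[T_j-2h,T_j+2h]$. Put $\delta=C_0/\sqrt k\le1$, and define
\[
A'=\{P\in A:P(q_N(1-u)\ge\tau+\delta h)\ge c\}.
\]
Let $E$ be the event that $q_N(1-u)\ge\tau+\delta h$ and that $|T_j-\tau|\le h$ for at least $ck/2$ blocks. For $P\in A'$, Hoeffding's inequality and $k\ge C_0^2$ give $P(E)\ge c-e^{-kc^2/2}\ge c/2$.

If $|T_j-\tau|\le h$, then $G_j(\tau+\delta h)-G_j(\tau)=\delta/4$. On $E$, every $t\ge\tau+\delta h$ therefore satisfies $W(t)-W(\tau)\ge cC_0/8$, and so
\[
w(t)\ge e^{cC_0/8-1}w(\tau)=\frac{32}{uc^2}\,w(\tau).
\]
By \eqref{eq:quant}, these $t$ have posterior mass at least $u$ on $E$. Since $w$ is determined by $Z^{(N)}$,
\[
w(\tau)\one_E\le\frac{c^2}{32}\int w\,d\mu_N=\frac{c^2}{32}\,\E[w(\tau)\mid Z^{(N)}].
\]
Taking conditional expectations gives \eqref{eq:bayes} with $L=1$, and Lemma \ref{lem:local} completes the proof.
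\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:honest}]
Fix $\eta\in(0,1/2)$, and take $\delta$ from Assumption \ref{as:opt}(ii). Let $C_0$ be the constant of Theorem \ref{thm:edge} for $c=\eta$ and $u=\alpha/2$. Since $r<1/2$, we can fix $k\ge C_0^2$ with $C_0C(2k)^r/\sqrt k\le\delta$.

For large $n$, apply Theorem \ref{thm:edge} with $A=\mathcal P_0$, total sample size $n$, block size $n'=\lfloor n/k\rfloor$, and $h=C(n')^{-r}\le C(2k)^rn^{-r}$. Its lower bound is eventually positive, because $\epsilon_n(\mathcal P_0)\to0$. Hence some $P\in\mathcal P_0$ satisfies
\[
P\big(q_n(1-\alpha/2)\ge\tau(P)+\delta n^{-r}\big)<\eta.
\]
Under the mixture in Assumption \ref{as:opt}(ii), the same event has probability below $2\eta$. It therefore has probability below $2\eta$ under some component $Q^n$. Since $\tau(Q)\ge\tau(P)+\delta n^{-r}$, the interval can contain $\tau(Q)$ only on this event. Thus $\cover_n(Q)<2\eta$, and $\eta$ was arbitrary.
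\end{proof}

\section{Proofs under Low-level Conditions}\label{app:low}

Below, $C$ denotes a constant that may change between occurrences. It does not depend on $n$, on $P$, or on the amplitude $\theta$ introduced later.

\begin{proof}[Proof of Proposition \ref{prop:overlap}]
Let $N_0$ be the number of treated units, and let $N_j$ be the number of controls with $X=j$. Under the posterior the $\beta_j$ are independent and log-concave, so $\tau$ is log-concave as well. Let $v_n^2$ be its posterior variance. A log-concave density on $\mathbb R$ is bounded by the reciprocal of its standard deviation \citep[Lemma 5.5]{LV2007}. Together with Chebyshev's inequality, this gives
\[
(1-\alpha)v_n\le|\C_n(\alpha)|\le|\C_n(\alpha')|\le2v_n\sqrt{2/\alpha'}.
\]
It remains to show that $v_n$ has exact order $s_n$.

If $N_j=0$, the posterior variance of $\beta_j$ equals its prior variance. Otherwise it is at most $1/N_j$, because a Gaussian density multiplied by a log-concave function has no larger variance than the Gaussian \citep{BL1976}. A binomial count with parameters $n$ and $\pi$ satisfies $\E[(1+N_j)^{-1}]\le\min\{1,1/(n\pi)\}$. Since $\kappa_0>2\kappa_1-1$,
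\[
\E_Pv_n^2\le\frac Cn+C\sum_{j\ge1}j^{-2\kappa_1}\min\{1,j^{\kappa_0}/n\}\le Cn^{-(2\kappa_1-1)/\kappa_0}=Cs_n^2.
\]

For the lower bound, let $J=\lceil bn^{1/\kappa_0}\rceil$ for a large constant $b$. The number of controls with $J<X\le2J$ is binomial with mean at most $J/4$. With probability tending to one, at least $J/2$ of these cells therefore contain no control. Each such cell adds at least a constant multiple of $J^{-2\kappa_1}$ to $v_n^2$, so $v_n^2\ge s_n^2/C$. This verifies Assumption \ref{as:slow}, and Theorem \ref{thm:cox} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:holder}]
We verify Assumption \ref{as:opt} with $\mathcal P_0=A$ and $\mathcal P_1=A^\varepsilon$. The constructions are standard ones from \citet{Stone1980} and \citet{Robins2009,Robins2017}. We give the details because part (ii) is needed at every $P\in\mathcal P(B)$.

\smallskip\noindent\emph{Upper bound in case (a).}
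Condition on the treatment indicators. With probability tending to one uniformly in $P$, both groups have at least $n/(2B)$ members. From half of the controls, compute the projection estimator $\widehat f_0$ on piecewise polynomials of degree less than $t$, using cubes with side of order $n^{-1/(2t+p)}$. Truncate it to $[1/B,B]$. The usual bias and variance bounds give
\[
\E_P\|\widehat f_0-f_0\|_2^2\le Cn^{-2t/(2t+p)}\le Cn^{-2r},
\]
where the last step is the condition on $t$.

Let $1/h=\lceil n^{2/(4s+p)}\rceil$. Let $K$ be the orthogonal projection in $L^2[0,1]^p$ onto piecewise polynomials of degree less than $s$ on the $h^{-p}$ cubes of side $h$. Its kernel satisfies $\sup_x\int|K(x,y)|\,dy\le C$ and $\iint K^2\le Ch^{-p}$, and $\|g-Kg\|_\infty\le Ch^s\|g\|_s$. Let $U_n$ be the average of $\Delta Y_iK(X_i,X_j)/\widehat f_0(X_i)$ over the remaining controls $i$ and all treated units $j$. Then
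\[
\E_P[U_n\mid\widehat f_0]-\int m_0f_1=\int m_0\Big(\frac{f_0}{\widehat f_0}-1\Big)Kf_1-\int(m_0-Km_0)(f_1-Kf_1).
\]
The right side is at most $C\|\widehat f_0-f_0\|_2+Ch^{2s}$ in absolute value. By the Hoeffding decomposition, the conditional variance of $U_n$ is at most $C(n^{-1}+n^{-2}h^{-p})\le Cn^{-2r}$. Let $T_n$ be the mean of $\Delta Y$ among the treated minus $U_n$. Then $T_n-\tau=O_P(n^{-r})$ uniformly over $\mathcal P(B)$.

\smallskip\noindent\emph{Upper bound in case (b).}
In each group, fit a polynomial of degree less than $s$ by least squares on the cube of side $h=n^{-1/(2s+p)}$ centered at $x_0$. Use the coordinates $(x-x_0)/h$ and divide the Gram matrix by $nh^p$. Its expectation has smallest eigenvalue at least $1/C$, and its entries have variance at most $C/(nh^p)\to0$. With probability tending to one, the fitted value at $x_0$ thus has conditional bias at most $Ch^s$ and conditional variance at most $C/(nh^p)$. The difference $T_n$ of the two fitted values satisfies $T_n-\tau=O_P(n^{-r})$ uniformly over $\mathcal P(B)$.

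In both cases this proves Assumption \ref{as:opt}(i). The same argument with $B'$ in place of $B$ shows that $T_n\pm Cn^{-r}$ is a confidence interval with the stated properties when $C$ is large.

\smallskip\noindent\emph{A bounded perturbation.}
Fix $P\in A$. Let $\E^c$ denote expectation given $X$ and $D=0$. Put $U=\Delta Y-m_0(X)$ and $\bar U=U\one\{U^2\le32B^2\}$. Since $\E^cU^2\ge1/B$ and $\E^cU^4\le16B$, we have $\E^c[U\bar U]\ge1/(2B)$. The function $\psi=(\bar U-\E^c\bar U)/\E^c[U\bar U]$ therefore satisfies
\[
|\psi|\le C,\qquad\E^c\psi=0,\qquad\E^c[\psi\,\Delta Y]=1.
\]
Multiplying the conditional law of the control outcome by $1-g(X)\psi$ replaces $m_0$ by $m_0-g$. It changes the conditional variance and fourth moment by factors $1+O(\|g\|_\infty)$.

\smallskip\noindent\emph{Lower bound in case (a).}
Take $h$ as in the upper bound for this case, so that $h^{2s}$ has order $n^{-r}$ and $n^2h^{4s+p}\le1$. Let $\varphi\ne0$ be a smooth function supported in the open unit cube with $\int\varphi=0$. Let $\varphi_j$ be its rescaled copies on the $h^{-p}$ cubes. For $\theta>0$ and signs $\lambda_j\in\{-1,1\}$, define
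\[
g_\lambda=\theta h^s\sum_j\lambda_j\varphi_j,\qquad\frac{dQ_\lambda}{dP}=1+g_\lambda(X)\,\omega,\qquad\omega=\frac D{f_1(X)}-(1-D)\psi.
\]
Under $Q_\lambda$, the functions $f_1$ and $m_0$ become $f_1+g_\lambda$ and $m_0-g_\lambda$, while $P(D=1)$, $f_0$ and $m_1$ are unchanged. We have $\|g_\lambda\|_s\le C\theta$ and $\|g_\lambda\|_\infty\to0$. Hence $Q_\lambda\in A^\varepsilon$ for small $\theta$ and large $n$. By \eqref{eq:att},
\[
\tau(Q_\lambda)-\tau(P)=\theta^2h^{2s}\int\varphi^2+\int g_\lambda(m_1-m_0+f_1).
\]
For uniformly random signs, the last term has second moment at most $C\theta^2h^{2s+p}=o(h^{4s})$. The difference is therefore at least $\frac12\theta^2h^{2s}\int\varphi^2$ for all but a fraction $o(1)$ of the signs.

Let $b_j=\theta^2h^{2s}\E_P[\varphi_j(X)^2\omega^2]\le C\theta^2h^{2s+p}$. Let $\bar Q$ be the uniform mixture of the laws $Q_\lambda^n$. With $\lambda$ and $\lambda'$ independent,
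\[
1+\chi^2(\bar Q,P^n)=\E_{\lambda,\lambda'}\Big(1+\sum_j\lambda_j\lambda_j'b_j\Big)^n\le\exp\Big(\frac{n^2}2\sum_jb_j^2\Big)\le e^{C\theta^4}.
\]
For small $\theta$ the total variation distance is thus at most $\eta/2$. Discarding the exceptional signs changes it by $o(1)$. All bounds are uniform in $P$, so Assumption \ref{as:opt}(ii) holds.

\smallskip\noindent\emph{Lower bound in case (b).}
Let $h=n^{-1/(2s+p)}$, and let $\varphi$ be smooth and compactly supported with $\varphi(0)=1$. Put $g(x)=\theta h^s\varphi((x-x_0)/h)$ and $dQ/dP=1-(1-D)g(X)\psi$. Then $Q\in A^\varepsilon$ for small $\theta$ and large $n$, and $\tau(Q)=\tau(P)+\theta n^{-r}$. Moreover,
\[
1+\chi^2(Q^n,P^n)\le\exp(C\theta^2nh^{2s+p})=e^{C\theta^2}.
\]
Taking $\theta$ small gives Assumption \ref{as:opt}(ii). Theorem \ref{thm:honest} now yields the proposition in both cases.
\end{proof}

\end{document}
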